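\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\Tr}{\mathrm{Tr}}

\title{On the linearity of totally invariant subvarieties of projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be an endomorphism of degree at least two of complex projective space. We prove the linearity conjecture: every subvariety $Z$ with $f^{-1}(Z)=Z$ is a linear subspace. Moreover, all such $Z$ are coordinate subspaces for a single system of coordinates. For an int-amplified endomorphism of any smooth projective variety, we prove that totally invariant subvarieties have smooth branches and that totally invariant divisors have normal crossings.
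\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a surjective endomorphism of a smooth complex projective variety $X$. A closed subset $Z$ is \emph{totally invariant} if $f^{-1}(Z)=Z$. These subsets govern much of the dynamics of $f$. For example, if $X=\PP^n$ and $\deg f>1$, the iterated preimages of a point equidistribute to the equilibrium measure exactly when the point lies in no proper totally invariant closed subset \cite{DS}.

This article is concerned with the \emph{linearity conjecture}, which predicts that for $X=\PP^n$ and $\deg f>1$ every irreducible totally invariant subvariety is a linear subspace. The problem goes back to Forn\ae ss and Sibony \cite{FS}. A proof was announced in \cite{BCS}, but it is regarded as incomplete, and the later literature treats the statement as a conjecture. For divisors, the work of Cerveau and Lins Neto, H\"oring and Mabed gives the following.

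\begin{thm}[\cite{CL,Hor,Mab}]\label{known}
Let $f$ be an endomorphism of $\PP^n$ with $\deg f>1$, and let $D$ be a totally invariant prime divisor. If $n\leq 3$, or if $D$ has at most isolated singularities, then $D$ is a hyperplane.
\end{thm}

The obstacle to going further is the lack of control on the singularities. Broustet and H\"oring showed that, for a polarized endomorphism of any smooth $X$, a totally invariant divisor $D$ gives a log canonical pair $(X,D)$ \cite{BrH}. To our knowledge, the conjecture has remained open both for divisors and in higher codimension.

We settle it in all dimensions and codimensions. Theorem~\ref{linear} shows that, in suitable coordinates, every totally invariant closed subset of $\PP^n$ is a union of coordinate subspaces. Conversely, every such union is totally invariant under $[x_0^2:\dots:x_n^2]$, so this is a complete classification. It rests on Theorem~\ref{branches}, which applies to int-amplified endomorphisms of arbitrary smooth projective varieties. There we prove that totally invariant subvarieties have smooth analytic branches, and we improve log canonicity to normal crossings. As a consequence, a Fano manifold of Picard number one is a projective space as soon as it has a non-invertible endomorphism with a totally invariant divisor (Corollary~\ref{fano}).

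Part of the proof resembles an argument in Costantini and Dang's study of the Rees algebra of the module of differentials \cite[Proposition 3.1]{CD}, although we use none of their statements. They convert their hypothesis into an equality between two ideals of Jacobian minors. The Euler relation and an acyclic Eagon--Northcott complex then force one variable into an ideal that cannot contain it. Here, total invariance gives an equality between the module spanned by the Jacobian minors of $Z$ and the module of top forms on a resolution of $Z$. A logarithmic Euler relation and an acyclic Koszul complex then force all the variables into an ideal generated by $\dim Z$ elements.

Two ideas come from earlier work. Splitting the pullback of differential forms by the trace is the method by which Kawakami and Totaro obtain Bott vanishing from an endomorphism \cite{KT,Tot}. Lemma~\ref{minimal} is modeled on the description of the parameter test module in characteristic $p$ as the smallest submodule stable under the trace of Frobenius (see \cite{BST}).

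\section{Preliminaries}\label{prelim}

We gather here the facts on traces of forms and on canonical modules that are used in Section~\ref{main}. Varieties are irreducible and defined over $\CC$, differentials are taken over $\CC$, and endomorphisms are surjective.

\begin{defn}[\cite{Meng}]
{\em An endomorphism $f$ of a smooth projective variety $X$ is \emph{int-amplified} if $f^*H-H$ is ample for some ample divisor $H$.}
\end{defn}

Such an $f$ is finite and flat, and its iterates are int-amplified. Every endomorphism of $\PP^n$ with $\deg f>1$ is an example. If $Z$ is totally invariant, then by flatness $f^{-1}$ permutes the irreducible components of $Z$. Hence each component is totally invariant under an iterate of $f$.

For a finite extension $L\subseteq L'$ of function fields we have $\Omega^p_{L'}=L'\otimes_L\Omega^p_L$, so the field trace gives a map $\Tr_{L'/L}\colon\Omega^p_{L'}\to\Omega^p_L$. A \emph{divisorial valuation ring} $V$ of $L$ is the local ring of a prime divisor on a normal model of $L$. If $t$ is a uniformizer, we put $\Omega^p_V(\log)=\Omega^p_V+\frac{dt}{t}\wedge\Omega_V^{p-1}$. The next two statements are standard, but we prove them because everything depends on their precise form.

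\begin{lemma}\label{dvr}
Let $V$ be a divisorial valuation ring of $L$, and let $V'$ be its integral closure in $L'$. Then:
\begin{itemize}
\item[(a)] $\Omega^p_{V'}(\log)=V'\otimes_V\Omega^p_V(\log)$.
\item[(b)] $\Tr_{L'/L}(\Omega^p_{V'})\subseteq\Omega^p_V$.
\item[(c)] If $\eta\in\Omega^p_{V'}$ restricts to zero on every residue field of $V'$, then $\Tr_{L'/L}(\eta)$ restricts to zero on the residue field of $V$.
\end{itemize}
\end{lemma}

\emph{Proof}. Let $\mathfrak r$ be the Jacobson radical of $V'$, and let $u_1,u_2,\ldots\in V$ lift a transcendence basis of the residue field. At a maximal ideal of $V'$ with uniformizer $s$, write $t=us^e$ with $u$ a unit. Then $dt/t=e\,ds/s+du/u$. So $dt/t$ and the $du_i$ form a basis of the logarithmic $1$-forms of both $V$ and $V'$, which proves (a). Moreover,
$$\Omega^p_{V'}=\bigoplus_{|I|=p}V'\,du_I\ \oplus\bigoplus_{|I|=p-1}\mathfrak r\,\frac{dt}{t}\wedge du_I,$$
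and there is a similar decomposition of $\Omega^p_V$. A form restricts to zero on all residue fields exactly when its coefficients in the first sum lie in $\mathfrak r$. Since $\Tr(V')\subseteq V$ and $\Tr(\mathfrak r)\subseteq tV$, (b) and (c) follow. $\blacksquare$\\

For a closed subset $Z$ of a smooth variety $X$, let $\KK_Z^p\subseteq\Omega^p_X$ be the sheaf of forms that restrict to zero at the generic point of each component of $Z$.

\begin{prop}\label{trace}
Let $f$ be a finite endomorphism of a smooth variety $X$. The trace defines an $\OO_X$-linear map $\Tr\colon f_*\Omega^p_X\to\Omega^p_X$ with $\Tr\circ f^*=\deg f$. Let $Z\neq X$ be a totally invariant subvariety, and let $L\subseteq L'$ be the extension of function fields given by $f|_Z$. Then:
\begin{itemize}
\item[(a)] $f^*$ and $\Tr$ preserve $\KK^p_Z$.
\item[(b)] $\Tr(\eta)|_Z=\mu\,\Tr_{L'/L}(\eta|_Z)$, where $\mu=\deg f/[L':L]$.
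\end{itemize}
\end{prop}

\emph{Proof}. By Lemma~\ref{dvr}(b), the trace of a regular form is regular in codimension one, hence regular. The assertion on $f^*$ is clear.

Let $(O,\m)$ be the local ring of $X$ at the generic point of $Z$, and let $O'$ be the stalk of $f_*\OO_X$ there. By total invariance $O'$ is \emph{local}. It is finite free over $O$, its residue field is $L'$, and $O'/\m O'$ has length $\mu$. Let $V$ be the ring of the $\m$-adic order valuation, with residue field $\kappa\supseteq L$. Every residue field of $V'$ contains $L'$. So if $\eta\in\Omega^p_{O'}$ vanishes in $\Omega^p_{L'}$, then $\Tr(\eta)$ vanishes in $\Omega^p_\kappa$ by Lemma~\ref{dvr}(c). As $\Omega^p_L\to\Omega^p_\kappa$ is injective, this proves (a).

Modulo forms that vanish in $\Omega^p_{L'}$, every element of $\Omega^p_{O'}$ is a sum of terms $b\alpha$ with $b\in O'$ and $\alpha\in\Omega^p_O$. For these, $\Tr(b\alpha)=\Tr(b)\alpha$, and $\Tr(b)$ reduces to $\mu\,\Tr_{L'/L}(\bar b)$ modulo $\m$. This proves (b). $\blacksquare$\\

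Let $Z$ be a variety of dimension $m$ with function field $L$. The \emph{Grauert--Riemenschneider sheaf} is $\omega^\circ_Z=\pi_*\omega_Y$, where $\pi\colon Y\to Z$ is any resolution. For a domain $R$ essentially of finite type with fraction field $L$, the corresponding module $\omega^\circ_R$ consists of the forms in $\Omega^m_L$ that lie in $\Omega^m_V$ for every divisorial valuation ring $V\supseteq R$. It is a module over the normalization of $R$, and it contains the image of $\Omega^m_R$. By Lemma~\ref{dvr}(b), the trace maps $\omega^\circ_{R'}$ into $\omega^\circ_R$ for every finite extension of domains $R\subseteq R'$.

The acyclic complex we need is the Skoda complex (compare \cite[Section 9.6]{Laz}).

\begin{thm}\label{skoda}
Let $R$ be the local ring of a closed point on a variety of dimension $m\geq1$, and let $\mathfrak b\neq0$ be an ideal. Let $\pi\colon Y\to\mathrm{Spec}\,R$ be a projective resolution with $\mathfrak b\OO_Y=\OO_Y(-G)$, and put $\omega_j=\Gamma(Y,\omega_Y(-jG))$. There are $x_1,\dots,x_m\in\mathfrak b$ that generate $\OO_Y(-G)$, and for any such elements the Koszul differentials give an exact sequence
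$$0\to\omega_0\to\omega_1^{\oplus m}\to\omega_2^{\oplus\binom m2}\to\dots\to\omega_{m-1}^{\oplus m}\to\omega_m\to0 .$$
In particular, $\omega_m=(x_1,\dots,x_m)\,\omega_{m-1}\subseteq\mathfrak b\,\omega^\circ_R$.
\end{thm}

Indeed, $\mathfrak b$ has a reduction generated by $m$ elements, and their Koszul complex on $Y$ is exact. It stays exact on global sections because $R^i\pi_*\omega_Y(-jG)=0$ for $i>0$ and $j\geq0$, by relative Kawamata--Viehweg vanishing.

Finally, we recall three well-known facts.

\begin{prop}\label{facts}\
\begin{itemize}
\item[(a)] Let $B$ be a normal local domain essentially of finite type over $\CC$ whose canonical module $\omega_B$ is maximal Cohen--Macaulay. Then $B$ is Cohen--Macaulay, and $\omega_B/\q\omega_B$ is a faithful $B/\q$-module for every parameter ideal $\q$.
\item[(b)] Let $M$ be a finite graded module over a standard graded polynomial ring. If $H^i_\m(M)_k=0$ for all $i$ and all $k\geq1$, then $M$ is generated in degrees at most $\dim M$.
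\item[(c)] If an effective $\mathbb Q$-divisor $\Delta$ on a smooth variety $Y$ has multiplicity less than $1$ at every point, then $(Y,\Delta)$ is klt.
\end{itemize}
\end{prop}

For (a), note that $B=\mathrm{Hom}_B(\omega_B,\omega_B)$ is the canonical dual of a Cohen--Macaulay module, and that $\omega_B/\q\omega_B$ is then the canonical module of $B/\q$ \cite[Section 3.3]{BH}. In (b), the Castelnuovo--Mumford regularity of $M$ is at most $\dim M$. Part (c) is \cite[Proposition 9.5.13]{Laz}.

\section{Totally invariant subvarieties}\label{main}

The heart of the argument is the smoothness criterion in Proposition~\ref{criterion}. To illustrate it, let $R$ be a standard graded domain of dimension $m$, and let $J$ be the image of $\Omega^m_R$ in the rational $m$-forms. Up to a common factor, the natural generators of $J$ are minors of the Jacobian matrix of $R$. For linear forms $y,x_1,\dots,x_m$, the Euler relation gives the following relation among them, of the type exploited in \cite{CD}:
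$$y\,dx_1\wedge\dots\wedge dx_m=\sum_{i=1}^m x_i\,dx_1\wedge\dots\wedge dx_{i-1}\wedge dy\wedge dx_{i+1}\wedge\dots\wedge dx_m .$$
Thus $y$ multiplies this minor into $(x_1,\dots,x_m)J$. We prove a local version of this containment, and use acyclicity to cancel $J$ from it. A related criterion for Cohen--Macaulay rings, with $\omega_R$ in place of $\omega_R^\circ$, is due to Kunz and Waldi \cite{KW}.

\begin{prop}\label{criterion}
Let $(R,\m)$ be the local ring of a closed point on a variety of dimension $m\geq1$, and let $\bar R$ be its normalization. If $\Omega^m_R\to\omega^\circ_R$ is surjective, then $\bar R$ is regular and $\m\bar R$ is its Jacobson radical. That is, all analytic branches of $R$ are smooth.
\end{prop}

\emph{Proof}. Apply Theorem~\ref{skoda} to $\mathfrak b=\m$, choosing $Y$ so that $E=G_{\mathrm{red}}$ has simple normal crossings. Write $\q=(x_1,\dots,x_m)$, which is $\m$-primary.

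In local coordinates $t_i$ on $Y$, an element $g\in\m$ has the form $t^ah$, where the monomial $t^a$ defines $G$. The Euler relation for this monomial gives
$$dg=t^a\Big(h\sum_i a_i\frac{dt_i}{t_i}+dh\Big)\in\Omega^1_Y(\log E)(-G).$$
The module $\Omega^m_R$ is generated by the forms $dg_1\wedge\dots\wedge dg_m$ with $g_i\in\m$. Hence the hypothesis yields
\begin{equation}\label{euler}
\omega_0=\omega^\circ_R\subseteq\Gamma\big(Y,\omega_Y(E-mG)\big).
\end{equation}

Since $E\leq G$, it follows from (\ref{euler}) that $\omega_0=\omega_1=\dots=\omega_{m-1}$. The exact sequence of Theorem~\ref{skoda} now says that the Koszul complex of $x_1,\dots,x_m$ on $\omega_0$ is acyclic. Therefore $\omega_0$ is a maximal Cohen--Macaulay module.

Let $\mathfrak n$ be the Jacobson radical of $\bar R$. Its elements vanish on $E$, so (\ref{euler}) also gives
\begin{equation}\label{contain}
\mathfrak n\,\omega_0\subseteq\omega_m=\q\,\omega_{m-1}=\q\,\omega_0 .
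\end{equation}

Let $B$ be the localization of $\bar R$ at a maximal ideal. The localization of $\omega_0$ agrees with $\omega_B$ in codimension one. Being maximal Cohen--Macaulay, it equals $\omega_B$. By Proposition~\ref{facts}(a), the module $\omega_B/\q\omega_B$ is faithful over $B/\q B$, and by (\ref{contain}) it is killed by $\mathfrak n$. Hence $\mathfrak nB=\q B=\m B$. This ideal is generated by $m$ elements, so $B$ is regular. $\blacksquare$\\

The next lemma will supply the hypothesis of Proposition~\ref{criterion}.

\begin{lemma}\label{minimal}
Let $f$ be an int-amplified endomorphism of a smooth projective variety $X$, and let $Z$ be a totally invariant subvariety of dimension $m\geq1$. Let $J\subseteq\omega^\circ_Z$ be a nonzero coherent subsheaf such that the trace of $f|_Z$ maps $f_*J$ into $J$. Then $J=\omega^\circ_Z$.
\end{lemma}

\emph{Proof}. Choose an ample divisor $H$ and a number $\lambda>1$ such that $f^*H-\lambda H$ is nef. After replacing $H$ by a multiple, there is an effective divisor $B\sim H$ that does not contain $Z$ and whose local equations annihilate $\omega^\circ_Z/J$. For $N\geq1$ put
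$$B_N=\frac{1}{\deg f^N}\,(f^N)_*B .$$
Since $Z$ is totally invariant, the support of $B_N$ does not contain $Z$.

We first show that $B_N$ becomes small. On numerical classes of divisors we have $f_*f^*=\deg f$, and therefore also $f^*f_*=\deg f$. Thus $(f^N)^*B_N\equiv H$. As $(f^N)^*H-\lambda^NH$ is nef, so is $H-\lambda^NB_N$. Fix a projective resolution $\pi\colon Y\to Z$ and a very ample divisor $A$ on $Y$. For every $y\in Y$,
$$\mathrm{mult}_y(\pi^*B_N)\leq\pi^*B_N\cdot A^{m-1}\leq\lambda^{-N}\,\pi^*H\cdot A^{m-1}.$$
By Proposition~\ref{facts}(c), we may fix $N$ so that $(Y,m\,\pi^*B_N)$ is klt.

Let $z\in Z$ be a closed point. Put $R=\OO_{Z,z}$ and $R'=(f^N_*\OO_Z)_z$, with fraction fields $L\subseteq L'$, and let $\delta=[L':L]$. Choose an equation of $B$ on the semilocal ring $(f^N_*\OO_X)_z$, and let $c$ be its image in $R'$. The norm of this equation defines $(f^N)_*B$ at $z$. Its restriction to $Z$ is $\mathrm{Nm}_{L'/L}(c)^\mu$ with $\mu=\deg f^N/\delta$, by the length count in the proof of Proposition~\ref{trace}.

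Let $L''$ be a Galois closure of $L'/L$, and let $R''$ be the integral closure of $R$ in $L''$. Let $\mathfrak b\subseteq R''$ be the ideal generated by the images $c_1,\dots,c_\delta$ of $c$ under the $L$-embeddings $L'\to L''$. For every valuation $v$ of $L''$ that is nonnegative on $R''$,
\begin{equation}\label{average}
v(\mathfrak b)\leq\frac1\delta\,v(c_1\cdots c_\delta)=v(\pi^*B_N).
\end{equation}

Now let $0\neq\sigma\in\omega^\circ_R$. Suppose that $v$ is divisorial, and write $v|_L=ew$, where both $v$ and $w$ have value group $\mathbb Z$. The form $\sigma$ is regular on $Y$ over $z$, so $\mathrm{ord}_w(\sigma)+1$ is at least the log discrepancy of $w$ over $Y$. By Lemma~\ref{dvr}(a), the klt property and (\ref{average}),
$$\mathrm{ord}_v(\sigma)+1=e\,\big(\mathrm{ord}_w(\sigma)+1\big)>m\,v(\pi^*B_N)\geq m\,v(\mathfrak b).$$
Hence $\mathrm{ord}_v(\sigma)\geq m\,v(\mathfrak b)$ for all such $v$. Theorem~\ref{skoda}, applied at each maximal ideal of $R''$, shows that $\sigma\in\mathfrak b\,\omega^\circ_{R''}$.

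Write $\sigma=\sum c_i\eta_i$ with $\eta_i\in\omega^\circ_{R''}$, and choose $\gamma_i\in\mathrm{Gal}(L''/L)$ with $\gamma_i(c_i)=c$. The Galois group preserves $\omega^\circ_{R''}$, so $\eta=\sum\gamma_i(\eta_i)$ lies in $\omega^\circ_{R''}$. Taking traces, we obtain
$$[L'':L]\,\sigma=\Tr_{L''/L}(c\,\eta)=\Tr_{L'/L}\big(c\,\Tr_{L''/L'}(\eta)\big).$$
Here $c\,\Tr_{L''/L'}(\eta)\in c\,\omega^\circ_{R'}\subseteq(f^N_*J)_z$. Since $J$ is stable under the trace, $\sigma\in J_z$. $\blacksquare$\\

We can now prove our two main results.

\begin{thm}\label{branches}
Let $f$ be an int-amplified endomorphism of a smooth complex projective variety $X$.
\begin{itemize}
\item[(a)] Every totally invariant subvariety $Z$ has smooth analytic branches. Equivalently, its normalization is smooth and unramified over $Z$.
\item[(b)] Every totally invariant reduced divisor $D$ has normal crossings.
\end{itemize}
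\end{thm}

\emph{Proof}. For (a), we may assume that $0<m=\dim Z<\dim X$. By Proposition~\ref{trace}(b), the image of $\Omega^m_X$ in $\omega^\circ_Z$ is stable under the trace of $f|_Z$. It equals $\omega^\circ_Z$ by Lemma~\ref{minimal}, and Proposition~\ref{criterion} applies.

For (b), let $n=\dim X\geq2$. After replacing $f$ by an iterate, each component $D_i$ of $D$ is totally invariant. By Proposition~\ref{trace}, the image of $\KK^{n-1}_{D-D_i}$ in $\omega^\circ_{D_i}$ is stable under the trace. It is nonzero, so it is all of $\omega^\circ_{D_i}$. Thus $\Omega^{n-1}_X\to\bigoplus_i\omega^\circ_{D_i}$ is surjective.

Let $T_1,\dots,T_r\subset T_xX$ be the tangent spaces of the branches of $D$ at a point $x$. By (a), the fiber of this map at $x$ is
$$\textstyle\bigwedge^{n-1}T_x^*X\longrightarrow\bigoplus_{j=1}^r\bigwedge^{n-1}T_j^* .$$
Its surjectivity means that the conormal lines of the $T_j$ are linearly independent. $\blacksquare$\\

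\begin{thm}\label{linear}
Let $f$ be an endomorphism of $\PP^n_\CC$ with $\deg f>1$. There is a system of homogeneous coordinates in which every closed subset that is totally invariant under some iterate of $f$ is a union of coordinate subspaces. In particular, every totally invariant subvariety is linear.
\end{thm}

\emph{Proof}. Write $f=[F_0:\dots:F_n]$ with forms of degree $q\geq2$. They define a finite endomorphism $F$ of $\mathbb A=\CC^{n+1}$.

\emph{Step 1: linearity.} Let $Z$ be a totally invariant subvariety, with homogeneous coordinate ring $R$. The projective cone over $Z$ is totally invariant under the endomorphism $[F_0:\dots:F_n:x_{n+1}^q]$ of $\PP^{n+1}$. The normalization $\bar R$ is a nonnegatively graded domain with $\bar R_0=\CC$, so only one of its points lies over the vertex. By Theorem~\ref{branches}(a), $\bar R$ is regular and $R_+\bar R=\bar R_+$. Nakayama's lemma gives $R=\bar R$. A regular standard graded ring is a polynomial ring, so $Z$ is linear.

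\emph{Step 2: some modules of forms.} Take finitely many subvarieties, each totally invariant under an iterate of $f$. After passing to a common iterate, their affine cones are linear subspaces $U\subseteq\mathbb A$ with $F^{-1}(U)=U$. Let $\mathcal A$ be the family consisting of all their intersections, together with $0$ and $\mathbb A$. Every member of $\mathcal A$ is totally invariant under $F$. Fix $U\in\mathcal A$, and set
$$Q^p=\frac{\bigcap_{U'\subsetneq U}\KK^p_{U'}}{\KK^p_U+\bigcap_{U'\not\supseteq U}\KK^p_{U'}},$$
where $U'$ runs through $\mathcal A$ and an empty intersection means $\Omega^p_{\mathbb A}$. With $\deg x_i=\deg dx_i=1$, this is a finite graded module over $\CC[x_0,\dots,x_n]$, and it vanishes in degrees less than $p$.

By Proposition~\ref{trace}(a), pullback gives a split injection $Q^p\to F_*Q^p$, which multiplies degrees by $q$. Since $F_0,\dots,F_n$ generate an ideal primary to the homogeneous maximal ideal $\m$, we obtain injections
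$$H^i_\m(Q^p)_k\hookrightarrow H^i_\m(Q^p)_{qk}.$$
Local cohomology vanishes in large degrees, so $H^i_\m(Q^p)_k=0$ for all $k\geq1$. Proposition~\ref{facts}(b) now gives
\begin{equation}\label{dimbound}
Q^p\neq0\quad\Longrightarrow\quad\dim Q^p\geq p .
\end{equation}

\emph{Step 3: all the $Q^p$ vanish.} For $\Lambda\in\mathcal A$ with $\Lambda\subseteq U$, define $Q^p_\Lambda$ in the same way on the vector space $\mathbb A/\Lambda$, using $U/\Lambda$ and the subspaces $U'/\Lambda$ with $\Lambda\subseteq U'\in\mathcal A$. Thus $Q^p_0=Q^p$.

The module $Q^p$ is supported on $U$. Let $x\in U$, and let $\Lambda$ be the smallest member of $\mathcal A$ that contains $x$. Members not containing $\Lambda$ impose no condition near $x$. After choosing a splitting $\mathbb A=\Lambda\times\mathbb A/\Lambda$, the other members are products with $\Lambda$. Hence, near $x=(x,0)$,
\begin{equation}\label{product}
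Q^p\cong\bigoplus_{i+j=p}\Omega^i_\Lambda\otimes_\CC Q^j_\Lambda .
\end{equation}

Suppose that some $Q^p$ is nonzero. Choose $\Lambda$ of maximal dimension $s$ such that some $Q^j_\Lambda$ is nonzero. By (\ref{product}), $\dim Q^p\leq s$ for every $p$.

We claim that $j$ can be taken positive. We have $\Lambda\neq U$, since $Q^j_U=0$ by definition. So the functions in the numerator of $Q^0_\Lambda$ vanish at the origin, and $Q^0_\Lambda$ lives in positive degrees. The exterior derivative $d$ and the contraction $\iota$ with the Euler field preserve the forms vanishing on a linear subspace. They therefore act on $Q^\bullet_\Lambda$. By the Euler relation, $\iota(dg)=(\deg g)\,g$ for homogeneous $g$. Hence $d\colon Q^0_\Lambda\to Q^1_\Lambda$ is injective, which proves the claim.

Take $j\geq1$ with $Q^j_\Lambda\neq0$. Being graded, this module has a nonzero stalk at the origin. So (\ref{product}), at a general point of $\Lambda$, shows that $Q^{s+j}\neq0$. Then (\ref{dimbound}) gives $s\geq\dim Q^{s+j}\geq s+j$, a contradiction.

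\emph{Step 4: choice of coordinates.} Let $U^-$ be the sum of the members $U'\subsetneq U$, and let $W_U$ be the sum of the members $U'\not\supseteq U$. The vanishing of $Q^0$ in degree one says that $(U^-)^\perp=U^\perp+W_U^\perp$. In other words,
$$U\cap W_U=U^-\quad\text{for every }U\in\mathcal A .$$
Choose a complement $C_U$ of $U^-$ in $U$. By induction on dimension, $U=\sum_{U'\subseteq U}C_{U'}$.

The sum of all the $C_U$ is direct. Indeed, suppose that $\sum c_U=0$ with $c_U\in C_U$ not all zero, and take $U$ maximal with $c_U\neq0$. Then $c_U\in U\cap W_U=U^-$, which is impossible. So bases of the $C_U$ together form a basis of $\mathbb A$ in which every member of $\mathcal A$ is a coordinate subspace.

In particular, the finite collection chosen in Step 2 has fewer than $2^{n+1}$ members. Hence only finitely many subvarieties are totally invariant under some iterate, and we may apply the argument to all of them at once. The components of a totally invariant closed subset are among these subvarieties. $\blacksquare$\\

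\begin{cor}
An endomorphism $f$ of $\PP^n_\CC$ with $\deg f>1$ has at most $\binom{n+1}{m+1}$ totally invariant subvarieties of dimension $m$, and this bound is sharp.
\end{cor}

\emph{Proof}. This is the number of coordinate subspaces of dimension $m$. It is attained by $[x_0^2:\dots:x_n^2]$. $\blacksquare$\\

It is conjectured that $\PP^n$ is the only Fano manifold of Picard number one with an endomorphism of degree greater than one. Hwang and Nakayama proved this when the endomorphism is \'etale outside a totally invariant divisor \cite{HN}. Theorem~\ref{branches} allows us to drop the condition on the ramification.

\begin{cor}\label{fano}
Let $X$ be a complex Fano manifold of Picard number one and dimension $n$. If an endomorphism $f$ of $X$ with $\deg f>1$ has a nonzero totally invariant divisor, then $X\cong\PP^n$.
\end{cor}

\emph{Proof}. We may assume that $n\geq2$ and, after iterating, that a prime divisor $D$ is totally invariant. On $\mathrm{Pic}\,X\cong\mathbb Z$, the map $f^*$ is multiplication by some $q\geq2$, so $f$ is int-amplified. Put $A=-(K_X+D)$. By the ramification formula, $(q-1)A$ is linearly equivalent to the part of the ramification divisor other than $D$. If this part is zero, then $f$ is \'etale outside $D$ and \cite{HN} applies. So we may assume that $A$ is ample.

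We show that $D$ is smooth. It has normal crossings by Theorem~\ref{branches}. Let $\bar D$ be its normalization, and let $\Delta\subset\bar D$ be the preimage of its singular locus. Then $(\bar D,\Delta)$ is log canonical, and $-(K_{\bar D}+\Delta)$ is the pullback of $A$. Suppose that the largest number $r$ of branches at a point of $D$ is at least $2$. The locus $W$ of points with $r$ branches is smooth. Its preimage $W'\subset\bar D$ is \'etale of degree $r$ over $W$, and is a union of log canonical centers of $(\bar D,\Delta)$.

By the Ambro--Fujino vanishing theorem \cite[Theorem 11.1]{Fuj}, the ideal sheaf of a union of log canonical centers of a projective log canonical pair with ample anti-log-canonical divisor has no higher cohomology. Hence $W'$ is connected. By adjunction, $W'$ and $W$ are Fano manifolds or points. So $1=\chi(\OO_{W'})=r\,\chi(\OO_W)=r$, a contradiction.

By Proposition~\ref{trace}(a), the sheaf $\KK^{n-1}_D(A)$ is a direct summand of $f^N_*\big(\KK^{n-1}_D(q^NA)\big)$ for every $N$. Its first cohomology therefore vanishes, by Serre vanishing. Thus
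$$H^0\big(X,T_X(-D)\big)=H^0\big(X,\Omega^{n-1}_X(A)\big)\longrightarrow H^0\big(D,\omega_D(A)\big)=\CC$$
is surjective. Wahl's theorem \cite{Wahl} states that a projective manifold is a projective space if $H^0(X,T_X(-D))\neq0$ for some ample divisor $D$. $\blacksquare$\\

Characteristic zero is essential in Theorems~\ref{branches} and~\ref{linear}, because every subvariety defined over $\mathbb F_p$ is totally invariant under Frobenius. Also, Steps 2 and 3 of the proof of Theorem~\ref{linear} rely on the grading. We do not know whether, in the setting of Theorem~\ref{branches}, every totally invariant closed subset is locally a union of coordinate subspaces.

\end{document}
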